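\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\calclayout

\title{Strongly unbounded type without a perfect base field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[lem]{Question}
\numberwithin{equation}{section}

\newcommand{\End}{\operatorname{\mathsf{End}}}
\newcommand{\Hom}{\operatorname{\mathsf{Hom}}}
\newcommand{\Ext}{\operatorname{\mathsf{Ext}}}
\newcommand{\rad}{\operatorname{\mathsf{rad}}}
\newcommand{\gr}{\operatorname{\mathsf{gr}}}
\newcommand{\GL}{\operatorname{\mathsf{GL}}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\s{\sigma}
\def\p{\phi}
\def\kk{\kappa}
\def\m{\mathfrak m}
\def\C{{\mathsf C}}
\def\P{{\mathsf P}}
\def\tP{\widetilde{\mathsf P}}
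\def\M{{\mathcal M}}
\def\N{{\mathcal N}}

\begin{document}

\begin{abstract}
We prove the Second Brauer--Thrall Conjecture for artin algebras over
any commutative artinian ring whose residue fields are perfect or of
characteristic different from two. This includes all finite rings. For
abelian length categories over such rings, Krause's description of
finite type in terms of characters becomes unconditional.
\end{abstract}

\maketitle

\section{Introduction}

An algebra of infinite representation type is expected to have
infinitely many indecomposable modules of one and the same size. This is
the Second Brauer--Thrall Conjecture \cite{Ja}. It is known for finite
dimensional algebras over perfect fields, where one can pass to the
algebraic closure. A general artin algebra need not contain a field, and
an inseparable field extension may change the representation type.

Krause showed that a Hom-finite length category with finitely many simple
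objects is of finite type precisely when its space of irreducible
characters is discrete, provided that the conjecture holds for artin
algebras \cite[Theorem~3.4]{Kr}. In this note we prove the conjecture
apart from one inseparability phenomenon in characteristic two
(Theorem~\ref{th:BT}). With the same exception, Krause's theorem
therefore needs no conjecture (Theorem~\ref{th:main}).

We use the ray categories of Bautista, Gabriel, Roiter and Salmer\'on
\cite{BGRS}, together with the results of Fischbacher and Bongartz about
them. Over an algebraically closed field, a minimal counterexample is
shown to be isomorphic to the linearisation of its ray category. This is
not available here. Instead, we filter the algebra so that the
linearisation is its associated graded algebra, and we lift modules. If
the ray category is of finite type, the whole module category lifts
(Proposition~\ref{pr:finite}). Otherwise we lift a one-parameter family
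and show that its members stay non-isomorphic
(Proposition~\ref{pr:infinite}). Inseparable extensions of degree three
are treated directly. Those of degree two remain open, and the last
section describes that case.

\section{Artin algebras}

The \emph{endolength} of a module is its length over its endomorphism
ring. We use the conjecture in the form given by Crawley-Boevey
\cite[\S1.6]{CB91}.

\begin{conj}\label{co:BT}
A representation-infinite artin algebra has infinitely many
non-isomorphic indecomposable finite-length modules of the same
endolength.
\end{conj}

For algebras over an algebraically closed field this goes back to
Nazarova and Roiter \cite{NR} and was established by Bautista and
Bongartz \cite{Ba,Bo85}. For perfect fields see \cite{BS}, and
\cite{BPS} for a recent strengthening. The case of arbitrary fields is
recorded as open in \cite[\S4]{Sc}.

Let $A$ be an artin algebra over a commutative artinian ring $k$. For a
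simple module $S$, the centre of $\End(S)$ is a finite extension of a
residue field of $k$. Write $\iota(S)$ for its inseparable degree, and
consider the condition
\begin{equation}\tag{$*$}\label{eq:star}
\iota(S)/\iota(T)\notin\{2,\tfrac12\}\quad
\text{for all simple $S,T$ with $\Ext^1(S,T)\ne0$.}
\end{equation}
It holds automatically if each residue field of $k$ is perfect or of
characteristic different from two. In every characteristic it holds when
all $\End(S)$ have separable centre.

\begin{thm}\label{th:BT}
Conjecture~\ref{co:BT} holds for every artin algebra $A$ satisfying
\eqref{eq:star}. If such an $A$ is representation-infinite and the
residue fields of $k$ are infinite, then for infinitely many $n$ there
are infinitely many non-isomorphic indecomposable $A$-modules of
length $n$.
\end{thm}

In particular, the conjecture holds for all finite rings, and for all
finite dimensional algebras over fields of characteristic different from
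two. The proof occupies \S\S\ref{se:discrete}--\ref{se:thick}.

\section{Abelian length categories}

Let $k$ be a commutative ring and $\C$ a $k$-linear abelian length
category with finitely many simple objects, whose morphism sets have
finite length over $k$. Condition \eqref{eq:star} makes sense for $\C$.

We follow the terminology of \cite[\S3]{Kr}. A \emph{character} is a
function $\chi$ from the objects of $\C$ to $\mathbb N$ which is additive
on direct sums and satisfies $\chi(Y)\le\chi(X)+\chi(Z)$ whenever
$X\to Y\to Z\to0$ is exact. It is \emph{irreducible} if it is non-zero
and not a sum of two non-zero characters. An object $M$ gives the
\emph{finite} character $\chi_M$, which sends $X$ to the length of
$\Hom(X,M)$ over $\End(M)$. The \emph{degree} of $M$ is
$\sum_S\chi_M(S)$, summed over the simple objects. The irreducible
characters carry Ziegler's topology.

\begin{thm}\label{th:main}
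Suppose that $\C$ satisfies \eqref{eq:star}. Then the following are
equivalent.
\begin{enumerate}
\item $\C$ has finitely many indecomposable objects, up to isomorphism.
\item $\C$ has finitely many indecomposable objects of each degree.
\item All irreducible characters are finite.
\item The irreducible characters form a discrete space.
\end{enumerate}
\end{thm}
\begin{proof}
By \cite[Theorem~3.4]{Kr}, conditions (2)--(4) are equivalent, and
clearly (1) implies (2). The proof given there shows that all four fail
unless $\C$ has enough injectives. In the remaining case $\C$ is the
category of finite-length modules over an artin algebra. The degree of a
module is at most its endolength, so (2) implies (1) by
Theorem~\ref{th:BT}.
\end{proof}

Thus a representation-infinite artin algebra satisfying \eqref{eq:star}
has a generic module, since generic modules correspond to the
irreducible characters that are not finite.

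\section{Discrete algebras}\label{se:discrete}

From now on, modules are left modules of finite length unless stated
otherwise. Call an artin algebra $A$ \emph{discrete} if it has finitely
many isomorphism classes of modules of each length. This property passes
to factor algebras and to the algebras $eAe$.

We work in the following setting. The ring $k$ is local, with maximal
ideal $\m$ and \emph{infinite} residue field $\kk$. The algebra $A$ is
basic, with radical $J$ and a complete set of primitive idempotents
$e_x$. Put
\[A(x,y)=e_yAe_x,\qquad P_x=Ae_x,\qquad R_x=A(x,x),\qquad
K_x=R_x/\rad R_x.\]
Each $K_x$ is assumed to be a \emph{purely inseparable field extension}
of $\kk$, and we view it inside an algebraic closure $F$ of $\kk$. We
write $[V]=\dim_\kk V$.

\begin{thm}\label{th:discrete}
In this setting, a discrete algebra satisfying \eqref{eq:star} is
representation-finite.
\end{thm}

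\begin{proof}[Deduction of Theorem~\ref{th:BT}]
Let $A$ be any representation-infinite artin algebra satisfying
\eqref{eq:star}. We may assume that $k$ is local. A separably closed
field has trivial Brauer group. So there is an infinite separable
algebraic extension field $\kk'$ of $\kk$ over which the endomorphism
rings of all simple modules become purely inseparable fields. Take
$\kk'$ of finite degree if $\kk$ is infinite, and $\kk'=F$ otherwise.
Lift $\kk'$ to a local $k$-algebra $k'$ which is a directed union of
finite \'etale local extensions $k_i$. Then $A'=A\otimes_kk'$ satisfies
\eqref{eq:star} and is Morita equivalent to an algebra as in our
setting.

Each $A'$-module $Y$ has the form $Y_i\otimes_{k_i}k'$. As an
$A$-module, it is a direct sum of copies of the finite-length module
$Y_i$. Every $A$-module $X$ is a summand of $X\otimes_kk'$. Hence $A'$
is representation-infinite, by the Krull--Schmidt--Azumaya theorem. So
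Theorem~\ref{th:discrete} yields infinitely many indecomposable
$A'$-modules $Y$ of the same length.

As $k_i$ is separable over $k$, each such $Y$ is a summand of
$X\otimes_kk'$ for an indecomposable summand $X$ of the $A$-module
$Y_i$. Infinitely many $X$ must occur. The endolength of $X$ is at most
the length of $Y$ over $k'$, which is bounded. This proves the first
assertion. If $\kk$ is infinite, then $k'$ is finite over $k$ and the
$X$ have bounded length. Smal\o's theorem \cite{Sm} says that an
infinite family of indecomposables in one length yields such families in
infinitely many lengths.
\end{proof}

Two elementary facts will be used repeatedly. First, two morphisms
$Q_1\to Q_0$ between the same projective modules have isomorphic
cokernels if and only if they are conjugate under the automorphisms of
$Q_1$ and $Q_0$. The second fact is a dimension count.

\begin{lem}\label{le:count}
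Let $B\neq0$ be a finite dimensional $\kk$-algebra. Suppose that
$B^\times$ acts algebraically on an affine space $V$ over $\kk$, and that
$\kk^\times$ acts trivially. If $[V]\ge[B]$, there are infinitely many
orbits of rational points.
\end{lem}
\begin{proof}
Each orbit lies in a proper closed subset, and the rational points are
dense.
\end{proof}

For a sub-bimodule $U\subseteq A(x,y)$ put $U^+=e_y(JU+UJ)e_x$, where
only the local radicals of $R_y$ and $R_x$ contribute. We also write $J$
for these local radicals when the vertices are fixed, so that
$U^+=JU+UJ$. The next lemma is a variant of Jans' distributivity
criterion \cite{Ja}.

\begin{lem}\label{le:layer}
Let $A$ be discrete and $B\ne0$ a subquotient of the bimodule $A(x,y)$
which is annihilated by $J$ on both sides. Then $B$ is isomorphic to the
compositum $K_xK_y$. Either $K_x=K_y$, or one of these fields has degree
$2$ or $3$ over the other. The sub-bimodules of $A(x,y)$ form a chain.
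\end{lem}
\begin{proof}
Write $B=U/U'$ and consider the morphisms $P_y^m\to P_x^n$ with entries
in $U$. As $A$ is discrete, $\GL_m(K_y)\times\GL_n(K_x)$ has finitely
many orbits on the $m\times n$ matrices over $B$. Lemma~\ref{le:count}
gives $mn[B]<m^2[K_y]+n^2[K_x]$ for all $m,n\ge1$. Thus
$[B]^2<4[K_x][K_y]$. The ring $K_y\otimes_\kk K_x$ is local with residue
field $L=K_xK_y$. If $B$ has length $l$ over it, then
$l^2[L:K_x][L:K_y]\le3$. This proves the first two claims. The last
follows because $U/U^+$ is simple for every $U\neq 0$.
\end{proof}

Call $A$ \emph{split} if all $K_x$ equal one field $K$. The following
lemma is an analogue of a theorem of Crawley-Boevey for rings of finite
type \cite{CB93}.

\begin{lem}\label{le:residue}
Let $A$ be discrete and split. Then $\End(Z)/\rad\End(Z)\cong K$ as
$\kk$-algebras for every indecomposable module $Z$.
\end{lem}
\begin{proof}
Choose a projective presentation $\p\colon Q_1\to Q_0$ of $Z$. The
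module $H_0=\Hom(Q_1,Q_0)$ is a bimodule over
$E_0=\End(Q_1)\times\End(Q_0)$, and $\d(e)=e\p-\p e$ is a derivation.
Define inductively $H_{i+1}$ to be a maximal $E_i$-sub-bimodule of
$H_i$, and put $E_{i+1}=\d^{-1}(H_{i+1})$. This is a subalgebra of
$E_i$.

Suppose $e(\p+h)=(\p+h')e$ with $e\in E_0$ and $h,h'\in H_i$. Then
$\d(e)=h'e-eh$, and induction gives $e\in E_i$. So discreteness implies
that $E_i^\times$ has finitely many orbits on $\p+H_i$. The same holds
for the induced action
\[e\cdot v=(\d(e)+ev)e^{-1}\qquad\text{on }V=H_i/H_{i+1}.\]

We show that $\bar E_i=E_i/\rad E_i$ is a product of matrix algebras
over $K$. This is true for $i=0$. Assume it for $i$. Then
$V=\Hom_K(W,W')$ for simple $\bar E_i$-modules $W,W'$. Let
$\bar\d\colon E_i\to V$ be induced by $\d$. The image of $\rad E_i$ is a
sub-bimodule of $V$. If it equals $V$, then $E_{i+1}$ maps onto
$\bar E_i$ and we are done. Otherwise $\bar\d$ factors through
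$\bar E_i$.

If $W\cong W'$, the action on $V=\End_K(W)$ factors through $\GL_K(W)$,
and $\kk^\times$ acts trivially. This contradicts Lemma~\ref{le:count}.
So there is a central idempotent $\varepsilon\in\bar E_i$ acting on $V$
as $1$ from the left and as $0$ from the right. Applying $\bar\d$ to
$\varepsilon e=e\varepsilon$ gives $\bar\d(e)=em-me$, where
$m=\bar\d(\varepsilon)$. Hence the image of $E_{i+1}$ in $\bar E_i$ is
the product of the endomorphism algebra of the $K$-linear map
$m\colon W\to W'$ with the remaining factors. The claim follows for
$i+1$.

Eventually $H_i=0$, and then $E_i=\End(\p)$ maps onto $\End(Z)$.
\end{proof}

\section{Ray categories}\label{se:ray}

In this section $A$ is discrete, connected and split. The definitions
follow \cite{BGRS} and \cite[\S13]{GR}; we check that they do not need a
base field.

By Lemma~\ref{le:layer}, each $U/U^+$ is a copy of $K$ on which the left
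and right actions agree. For $U=A(x,y)$ we have $JU=U^+$ or $UJ=U^+$. In
the first case $A(x,y)$ is a uniserial $R_y$-module and all its
$R_y$-submodules are sub-bimodules; we call it \emph{transit}. The second
case is dual, and we call it \emph{cotransit}.

A \emph{ray} $\mu\colon x\to y$ is a non-zero sub-bimodule $U_\mu$ of
$A(x,y)$. The elements of $U_\mu\smallsetminus U_\mu^+$ \emph{represent}
$\mu$. A ray $\nu$ is \emph{deeper} than $\mu$ if
$U_\nu\subsetneq U_\mu$. For $\a\colon x\to z$ and $\b\colon z\to y$,
define $\b\a$ to be the ray $U_\b U_\a$ if $U_\b JU_\a\ne U_\b U_\a$,
and put $\b\a=0$ otherwise. At each vertex, $t$ denotes the ray given by
the local radical, or $0$ if this vanishes.

\begin{lem}\label{le:ray}
\begin{enumerate}
\item The rays and zero morphisms form a \emph{ray category} $\P$. That
is, composition is associative; the rays $x\to x$ are the powers of $t$;
for given $x,y$, either all rays deeper than any $\mu\colon x\to y$ have
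the form $t^j\mu$, or they all have the form $\mu t^j$; and
$\g\mu\a=\g\nu\a\ne0$ implies $\mu=\nu$.
\item If $\b\a\ne0$, a product of representatives represents $\b\a$.
Whenever $U_\b U_\a\ne0$, this bimodule is a ray of the form $\b t^i\a$.
\item If $a$ represents $\a\colon x\to z$, then each non-zero element of
$A(z,y)a$ represents a ray $\b\a$. The dual statement holds as well.
\end{enumerate}
\end{lem}
\begin{proof}
Since sub-bimodules form chains, $\b\a\ne0$ means that $U_\b U_\a\neq0$
and
\[U_\b^+U_\a+U_\b U_\a^+\subseteq(U_\b U_\a)^+.\]
This gives the first part of (2). It also shows that each of $(\g\b)\a$
and $\g(\b\a)$ is non-zero precisely when both $U_\g JU_\b U_\a$ and
$U_\g U_\b JU_\a$ are properly contained in $U_\g U_\b U_\a$.
Associativity and cancellation follow. The rest of (1) restates the
transit alternative. For the second part of (2), take $i$ maximal with
$U_\b J^iU_\a=U_\b U_\a$.

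(3) Suppose $A(x,z)$ is transit. Then $A(z,y)a=A(z,y)U_\a$ is zero or a
ray $\b\a$, by (2). Each deeper ray is $t^j\b\a$ or
$\b\a t^j=\b t^l\a$. Suppose $A(x,z)$ is cotransit. Then
$U_\b JU_\a\subseteq U_\b U_\a J$, so $\b\a\ne0$ whenever
$U_\b U_\a\ne0$. Now apply (2).
\end{proof}

Two rays with a common source are \emph{incomparable} if neither is a
left multiple of the other. For a common target the definition is dual.
A \emph{zigzag} is an infinite sequence of rays in which neighbours
alternately share their source and their target, and are incomparable
there. The next lemma is a form of the cleaving argument in
\cite[\S3]{BGRS}.

\begin{lem}\label{le:zigzag}
The category $\P$ contains no zigzag.
\end{lem}
\begin{proof}
Otherwise there is a periodic one, with sources $x_1,\dots,x_n$ and
targets $y_1,\dots,y_n$, where $n\ge2$. Choose representatives of its
$2n$ rays and multiply one fixed representative by
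$\lambda\in k^\times$. They form a matrix $\p_\lambda$, which describes
a morphism $\bigoplus P_{y_i}\to\bigoplus P_{x_j}$.

Suppose $g\p_\lambda=\p_\mu h$. Consider the entry belonging to a ray
$\rho\colon x_j\to y_i$ of the zigzag. Let $a$ represent $\rho$, and let
$a',a''$ represent its neighbours at $x_j$ and $y_i$. We get
\[c\,g_{ii}a-c'ah_{jj}=ba'+a''b'\]
for some $b,b'$. Here $(c,c')=(\lambda,\mu)$ for the distinguished ray,
and $(c,c')=(1,1)$ otherwise.

Assume that $A(x_j,y_i)$ is transit; the other case is dual. The left
multiples of $a'$ in it form a sub-bimodule. By Lemma~\ref{le:ray}(3),
this contains no representative of $\rho$, so it lies in $U_\rho^+$.
Hence $a''b'\in U_\rho$. The dual statement gives $a''b'\in U_\rho^+$.
Therefore $\bar c\,\bar g_{ii}=\bar c'\bar h_{jj}$ in $K$. Going round
the zigzag, we find $\bar g_{11}=0$ whenever $\bar\lambda\ne\bar\mu$.

As $A$ is discrete, there are infinitely many $\lambda$ with distinct
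residues such that $g_\lambda\p_\lambda=\p h_\lambda$ for a fixed $\p$
and invertible $g_\lambda,h_\lambda$. The $k$-linear map
$g\mapsto\overline{(g_\mu^{-1}g)}_{11}$ sends $g_\mu$ to $1$ and all
other $g_\lambda$ to $0$. So the $g_\lambda$ are linearly independent
modulo $\m$ in a $k$-module of finite length. This is impossible.
\end{proof}

We recall what is known about ray categories. The \emph{arrows} are the
irreducible rays, and each path of arrows represents a ray or zero.
\emph{Interlacing} is the equivalence relation on paths generated by
replacing a proper subpath by another path that represents the same ray.
A \emph{contour} is a pair of non-interlaced paths representing the same
ray $\rho$. It is \emph{deep} if $t\rho=0=\rho t$. The representation
type of a ray category $\P$ is that of its linearisation $F\P$. Four
pairwise incomparable rays with a common source form a cleaving diagram
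of type $\widetilde D_4$, so they force infinite type \cite[13.8]{GR}.

\begin{thm}\label{th:known}
Let $\P$ be a finite connected ray category without zigzags. Let $\tP$ be
its universal cover and $\Pi$ its fundamental group.
\begin{enumerate}
\item The group $\Pi$ is free, the quiver of $\tP$ has no oriented
cycles, and $H^2(\P,Z)=0$ for every abelian group $Z$.
\item If $\P$ is representation-finite, then $F\tP$ is locally
representation-finite and every $F\P$-module is a push-down. The
Auslander--Reiten quiver of $F\tP$ is connected and has an integer
function $h$ with $h(Y)=h(X)+1$ for each arrow $X\to Y$.
\item If $\P$ is representation-infinite, then $\tP$ has a finite convex
subcategory $\C$ such that $F\C$ is tame concealed and all proper convex
subcategories of $\C$ are representation-directed.
\item If $\P$ is minimal representation-infinite, all its contours are
deep.
\end{enumerate}
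\end{thm}
\begin{proof}
For (1) see \cite{BGRS,Fi}, and for (2) see \cite{BG,BrG}. Part (3) is
Bongartz's criterion \cite{Bo84a,Bo84b}. These results are presented in
\cite[\S\S13--14]{GR} and \cite{Bo13}. Part (4) is
\cite[Theorem~3]{Bo12}.
\end{proof}

By (1), there is at most one ray between two objects of $\tP$. The
indecomposable modules over a representation-directed convex subcategory
are obtained by knitting. They are therefore defined over the prime
field, and we may use them over $\kk$ or $K$.

A \emph{grading} $d$ of $\P$ assigns positive integers to the
non-identity rays and $0$ to the identities, such that
$d(\b\a)=d(\b)+d(\a)$ whenever $\b\a\ne0$. Deeper rays then have larger
degree. Put
\[F^nA=\sum_{d(\mu)\ge n}U_\mu.\]
By Lemma~\ref{le:ray}(2), this is a finite multiplicative filtration,
and $\gr A$ is the linearisation of $\P$ over $K$ twisted by a
$2$-cocycle with values in $K^\times$. Theorem~\ref{th:known}(1) gives
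\begin{equation}\label{eq:gr}
\gr A\cong G:=K\P.
\end{equation}
Note that $\m A\subseteq F^1A$.

A non-zero morphism $f$ of filtered $A$-modules raises the filtration by
some maximal amount. The homogeneous $G$-morphism of that degree which it
induces is its \emph{leading term}. If $f$ and $f'$ have the same leading
term, then $f-f'$ is zero or has higher degree. All filtrations are
finite, so repeated subtraction of this kind terminates.

\begin{prop}\label{pr:finite}
A representation-finite ray category has a grading. If $\P$ is
representation-finite, then so is $A$.
\end{prop}
\begin{proof}
Take $h$ as in Theorem~\ref{th:known}(2), on each connected component.
For indecomposable $K\tP$-modules $X,Y$, a non-zero non-invertible
morphism $X\to Y$ forces $h(X)<h(Y)$. If $\Ext^i(X,Y)\ne0$ for some
$i\ge1$, there is a chain of such morphisms from $Y$ to $X$, so
$h(Y)<h(X)$. For $g\in\Pi$, the number $h(gX)-h(X)$ does not depend on
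$X$. Hence
\[d(\rho)=h(P_{\tilde x})-h(P_{\tilde y}),\]
for any lift $\tilde x\to\tilde y$ of $\rho$, defines a grading.

Grade the push-down of $X$ by placing $X(\tilde x)$ in degree
$h(X)-h(P_{\tilde x})$. Then $\Ext^i_G$ between the push-downs of $X$
and $Y$ is $\bigoplus_g\Ext^i(X,gY)$, and the summand for $g$ has degree
$h(gY)-h(X)$. Let $N$ be the sum of all indecomposable $G$-modules,
graded in this way. Then $\End_G(N)$ lives in degrees $\ge0$, while
$\Ext^1_G(N,N)$ and $\Ext^2_G(N,N)$ live in degrees $<0$.

Each indecomposable summand $X$ of $N$ is the associated graded module of
a filtered $A$-module. To see this, lift the terms and the differential
of a graded projective resolution of $X$. Let $\partial$ be the lifted
differential. If $\partial^2$ has degree $s>0$, its leading term is a
cocycle representing an element of $\Ext^2_G(X,X)_s=0$. So a correction
of $\partial$ in degree $s$ raises the degree of $\partial^2$. The
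corrections stabilise in each homological degree, and yield a complex
whose cokernel lifts $X$. For projective or injective $X$ we use the
projective or injective $A$-module with its natural filtration.

Let $\tilde N$ be the sum of these lifts. Every homogeneous endomorphism
of $N$ is a leading term. Indeed, lift it to the resolutions and correct
it in the same way. The obstructions lie in $\Ext^1_G(N,N)_s$ with $s>0$,
which vanishes. Thus $\gr\End_A(\tilde N)=\End_G(N)$. This is an
Auslander algebra, so it has global dimension at most two. The same bound
holds for $\End_A(\tilde N)$, because graded projective resolutions lift.

Finally, $\tilde N$ is a generator and a cogenerator. For any $A$-module
$Y$, an injective copresentation shows that $\Hom(\tilde N,Y)$ is
projective over $\End_A(\tilde N)$. So $Y$ is a summand of a power of
$\tilde N$.
\end{proof}

\section{Lifting a family}

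\begin{prop}\label{pr:infinite}
The ray category of a discrete split algebra is representation-finite.
\end{prop}

The proof needs three lemmas. Suppose that $A$ is a counterexample of
least length. Call a non-identity ray $\mu$ \emph{maximal} if all its
products with non-identity rays vanish. Then $U_\mu$ is an ideal, by
Lemma~\ref{le:ray}(2), and $A/U_\mu$ has ray category $\P/\mu$. So $\P$
is connected and minimal representation-infinite, and it has no zigzag.

Fix $\C\subseteq\tP$ as in Theorem~\ref{th:known}(3). Every maximal ray
$\mu$ has a lift in $\C$. Otherwise the $\C$-modules would push down to
infinitely many indecomposable modules over $\P/\mu$.

\begin{lem}\label{le:grading}
The category $\P$ has a grading.
\end{lem}
\begin{proof}
Suppose all paths representing some maximal ray $\mu$ are interlaced.
Then a grading of $\P/\mu$, which exists by
Proposition~\ref{pr:finite}, extends to $\P$. So assume that every
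maximal ray occurs in a contour.

Lift a maximal ray $\mu$ to $x\to y$ in $\C$. Let $I$ be the set of inner
vertices of the paths representing this lift. Write $p\le q$ if $x\to q$
factors through $p$. Then $p\le q$ holds whenever $p,q\in I$ and there is
a ray $p\to q$. Indeed, the convex hull of $x$ and $q$ is a proper
subcategory of $\C$, so it is representation-directed. The image of a
non-zero morphism from $P_x$ to the injective at $q$ is indecomposable,
and thus has convex support \cite[2.4]{Ri}. This support contains $p$.

Suppose $p_1,p_2,p_3\in I$ are pairwise incomparable. In the Grothendieck
group of $F\C$, the class
\[c=P_x+P_y-P_{p_1}-P_{p_2}-P_{p_3}\]
has Euler form $5+1-3-3=0$. Since $F\C$ is tame concealed, $c$ is a
multiple of a sincere dimension vector \cite[4.3]{Ri}. But $c(x)=1$ and
$c(p_1)=0$. So $I$ has width at most two. It is disconnected because
$\mu$ occurs in a contour, and hence consists of two chains.

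Thus each maximal ray $\mu_i$ is represented by exactly two paths
$v_i,w_i$, with different first arrows and different last arrows. Every
other ray is represented by a unique path.

Suppose there is no grading. By Stiemke's theorem of the alternative,
some combination $\sum n_i(v_i-w_i)$, viewed as a vector of arrow
multiplicities, is non-negative and non-zero. Interchanging $v_i$ and
$w_i$, and discarding the indices with $n_i=0$, we may assume that all
$n_i>0$. Then every arrow of any $w_i$ occurs in some $v_j$.

We claim the following. If $e$ is the first arrow of some $v_i$, then an
arrow $e'\ne e$ with the same source occurs in some $v_j$ at a position
other than the first. To see this, start with $i_1=i$. As long as
possible, choose $i_{m+1}$ so that $v_{i_{m+1}}$ and $w_{i_m}$ have the
same first arrow. If this never stops, delete the first arrows from
\[v_{i_1},\ w_{i_1},\ v_{i_2},\ w_{i_2},\ \dots\]
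The result is a zigzag. For $v_{i_m}$ and $w_{i_m}$ have different last
arrows, and neither of the distinct maximal paths $w_{i_m},v_{i_{m+1}}$
is an initial part of the other. So the process stops at some $m$, and
the first arrow of $w_{i_m}$ serves as $e'$.

Now take a proper non-trivial initial part $a_1$ of some $v_i$. The claim
gives a proper terminal part $b_1$ of some $v_j$ with the same source as
$a_1$ and a different first arrow. The dual claim gives a proper initial
part $a_2$ of some $v_l$ with the same target as $b_1$ and a different
last arrow. Continuing, we obtain a zigzag $a_1,b_1,a_2,\dots$, which is
a contradiction.
\end{proof}

Fix a grading $d$ and an isomorphism \eqref{eq:gr}. The next lemma plays
the role of the normalisation theorem in \cite{BGRS}.

\begin{lem}\label{le:sigma}
The rays $\rho$ have representatives $\s(\rho)\in A$, with class $\rho$
in $G$, such that $\s(\b)\s(\a)=\s(\b\a)$ for all composable $\a,\b$.
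Here $\s(0)=0$.
\end{lem}
\begin{proof}
Choose representatives with the right classes for the arrows, and extend
$\s$ multiplicatively to paths. Two paths representing the same ray
$\rho$ have the same value. If they are interlaced, this follows by
induction on $d(\rho)$. Otherwise they form a contour, which is deep by
Theorem~\ref{th:known}(4). Then their difference lies in $U_\rho^+=0$. So
$\s$ is defined on rays, for any such choice.

Call $(\b,\a)$ a \emph{minimal relation} if $\a$ is an arrow, $\b$ is a
ray, $\b\a=0$, and $\b'\a\ne0$ whenever $\b=\g\b'$ with $\g\ne1$. It
suffices to make the \emph{errors} $\s(\b)\s(\a)$ of all minimal
relations vanish. Suppose that each error lies in $F^{d(\b)+d(\a)+s}A$.
This holds for $s=1$. We show how to increase $s$.

Take a minimal relation whose error has degree exactly $d(\b)+d(\a)+s$.
By Lemma~\ref{le:ray}(3), the error represents $\b_1\a$, where $\b_1$ is
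deeper than $\b$. Since $t^j\b\a=0$, we have $\b_1=\b t^i$ and
$d(t^i)=s$. Replace $\s(\a)$ by $\s(\a)-c\,\s(t^i\a)$, where $\bar c\in K$
is the leading coefficient of the error. For a path $v$, this changes
$\s(v)$ modulo $F^{d(v)+s+1}A$ by
\[-\bar c\sum_{v=\g_2\a\g_1}\g_2t^i\a\g_1.\]
Let $v$ be a path for a minimal relation $(\b',\a')$, beginning with
$\a'$. We show that all terms of this sum vanish, apart from $\b t^i\a$
when $(\b',\a')=(\b,\a)$.

First let $\g_1$ be non-trivial. Then $\g_2\a\ne0$. If $\g_2t^i\a\ne0$,
it is deeper than $\g_2\a$, so it equals $t^j\g_2\a$ or $\g_2\a t^j$. In
the first case the term is $t^j\b'\a'=0$. In the second case cancellation
gives $t^i\a=\a t^j$, and so $\b t^i\a=\b\a t^j=0$, which is false.

Now let $\g_1$ be trivial. Suppose that $(\b',\a)$ is minimal, with
$\b'\ne\b$ and $\b't^i\a\ne0$. We claim that
\[\b,\quad\b',\quad\b t^i,\quad\b't^i\]
are pairwise incomparable. The first two are incomparable by minimality,
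and then the last two are by cancellation. Neither of the last two is a
left multiple of $\b$ or $\b'$, since they do not annihilate $\a$. For
degree reasons, $\b$ is not a left multiple of $\b t^i$. By symmetry it
remains to exclude $\b=\g\b't^i$. In that case $\b't^{2i}\a\ne0$, and
this ray equals $t^j\b't^i\a$ or $\b't^i\a t^j$. Cancellation gives
$\b't^i=t^j\b'$ or $t^i\a=\a t^j$. Either equation implies
$\b't^i\a=0$, so the claim holds.

None of the four rays is maximal. They therefore survive in $\P/\mu$ for
any maximal ray $\mu$, and make it representation-infinite. This
contradicts the minimality of $\P$.

So the correction improves one error and leaves the others unchanged at
level $s$. After finitely many corrections we can increase $s$. For large
$s$ all errors are zero.
\end{proof}

By Lemma~\ref{le:sigma}, there is a right exact $k$-linear functor
\[T=A\otimes_{k\tP}-\]
from $k\tP$-modules to $A$-modules. It sends the projective at $\tilde x$
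to $P_x$, and it satisfies $T(gX)=TX$ for $g\in\Pi$.

A \emph{lattice} is a $k\tP$-module $X$ of finite support whose values
are free of finite rank. Write $\bar X=X/\m X$, and let $X^K$ be the
push-down of $K\otimes_\kk\bar X$. Grade $X^K$ by a function on the
objects of $\tP$ which increases by $d(\rho)$ along each lift of $\rho$.
A projective resolution of $X$ splits over $k$. Applying $T$ gives a
filtered complex whose associated graded complex resolves $X^K$. So $TX$
is filtered with $\gr TX=X^K$, naturally in $X$. In particular, $TX$ has
length $[\bar X]$. Moreover,
\begin{equation}\label{eq:hom}
\Hom_G(X^K,Y^K)=\bigoplus_{g\in\Pi}K\otimes_\kk\Hom(\bar X,g\bar Y),
\end{equation}
and each summand is homogeneous.

We apply $T$ to two classes of $\kk\C$-modules. Let $\N$ consist of the
indecomposables supported on a proper convex subcategory of $\C$. Let
$\M$ be an infinite set of non-isomorphic modules which become simple
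homogeneous over $F$.

Such a set exists. A simple homogeneous $F\C$-module has a projective
resolution $0\to Q_1\to Q_0$ \cite[4.3]{Ri}. The morphisms with simple
homogeneous cokernel form a non-empty open subset of $\Hom(Q_1,Q_0)$
without a dense orbit, and the $\kk$-rational points are dense. The
modules in $\M$ have the same dimension and are pairwise orthogonal. Over
$F$, their proper submodules are preprojective and their proper quotients
are preinjective.

Each $Z\in\N\cup\M$ satisfies $\End(Z)=\kk$ and $\Ext^2(Z,Z)=0$. So $Z$
is the reduction of a $k\C$-lattice. Fix one, and write $TZ$ and $Z^K$
for the resulting modules. For $N\in\N$, an epimorphism $Z\to N$ forces
$\Ext^1(Z,N)=0$, and a monomorphism $N\to Z$ forces $\Ext^1(N,Z)=0$. For
$Z\in\N$ this holds by directedness, and for $Z\in\M$ by the description
above. Hence these morphisms lift to the lattices. So does any
isomorphism $N\cong gN'$ with $N,N'\in\N$.

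\begin{lem}\label{le:family}
For $Z\in\N\cup\M$, the module $TZ$ is indecomposable, and for every
$c\in K^\times$ it has an endomorphism with leading term
$c\cdot\mathrm{id}$. The modules $TM$ with $M\in\M$ are pairwise
non-isomorphic.
\end{lem}
\begin{proof}
We use induction on $n=[Z]$. Call $N\in\N$ \emph{short} if $[N]<n$.

Let $X,Y\in\N\cup\M$ have dimension at most $n$, and let
$f\colon X\to gY$ be non-invertible. If $g\ne1$, then $\C\cap g\C$ is a
proper convex subcategory of both $\C$ and $g\C$. If $g=1$ and $f\ne0$,
one of $X,Y$ lies in $\N$. In both cases, decomposing the image writes
$f$ as a sum of composites
\[X\overset{q}{\twoheadrightarrow}N\cong gN'
\overset{gi}{\rightarrowtail}gY\]
with $N,N'$ short. All three factors lift to lattices. By induction,
scalars in $K$ lift to $TN$. So for every $c\in K$ the morphism
$c\otimes f$ in \eqref{eq:hom}, if non-zero, is the leading term of a sum
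of morphisms
\begin{equation}\label{eq:short}
TX\xrightarrow{\ Tq\ }TN\longrightarrow TN'\xrightarrow{\ Ti\ }TY.
\end{equation}
Subtracting leading terms, we obtain two statements.
\begin{enumerate}
\item[(a)] If $X$ is not isomorphic to a translate of $Y$, every
morphism $TX\to TY$ is a sum of morphisms \eqref{eq:short}.
\item[(b)] Modulo such sums, each endomorphism of $TZ$ is zero or has
leading term $c\cdot\mathrm{id}$ with $c\in K^\times$. In the second case
it is invertible.
\end{enumerate}
In (b) we use that $gZ\not\cong Z$ for $g\ne1$, since $\Pi$ is
torsion-free.

Let $N_0$ be short. By (a), any composite $TN_0\to TZ\to TN_0$ is a sum
of morphisms which factor through some $T(qi)\colon TN'\to TN$. Here
$i\colon N'\to Z$ and $q\colon Z\to N$ are morphisms of lattices, and
$N,N'$ are short. The reduction of $qi$ is not invertible, since $Z$ is
indecomposable. If $[N]\ne[N']$, then $TN$ and $TN'$ have different
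lengths. If $[N]=[N']$, then $qi$ has a non-zero cokernel. The functor
$T$ is right exact and does not annihilate simple modules, so $T(qi)$ is
not surjective.

In either case $T(qi)$ is a non-isomorphism between indecomposable
modules. Therefore $TN_0$ is not a summand of $TZ$. It follows that the
endomorphisms \eqref{eq:short} lie in $\rad\End(TZ)$. By (b), the ring
$\End(TZ)$ is local. Its residue field is identified with the subfield of
$K$ formed by $0$ and the scalars $c$ which occur in (b).
Lemma~\ref{le:residue} shows that this subfield has the same degree over
$\kk$ as $K$, so it equals $K$.

Finally, distinct $M,M'\in\M$ are not translates of each other, because
both have support $\C$. By (a), every morphism $TM\to TM'$ factors
through a sum of modules $TN$ with $N$ short. It is therefore not
invertible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:infinite}]
The modules $TM$ with $M\in\M$ are infinitely many non-isomorphic modules
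of the same length. This contradicts the discreteness of $A$.
\end{proof}

\section{Inseparable arrows}\label{se:thick}

We return to the setting of \S\ref{se:discrete}, and $J$ is again the
radical of $A$. There is an \emph{arrow} $x\to y$ if
$B(x,y)=e_y(J/J^2)e_x$ is non-zero. Call it \emph{thick} if $K_x\ne K_y$.
For a discrete algebra satisfying \eqref{eq:star}, Lemma~\ref{le:layer}
shows that the two fields at a thick arrow form an extension of degree
three.

\begin{lem}\label{le:thick}
Let $A$ be discrete and satisfy \eqref{eq:star}, and let $x\to y$ be
thick.
\begin{enumerate}
\item No other arrow starts at $x$, and no other arrow ends at $y$.
\item If $y\to z$ is an arrow and $A(x,z)\ne0$, then $K_z=K_x$. The dual
statement holds as well.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $x\to y'$ be a second arrow. Put $B=B(x,y)$ and $B'=B(x,y')$.
Then $[B]^2=3[K_x][K_y]$ and $[B']^2\ge[K_x][K_{y'}]$. Completing squares
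gives positive integers $a,b,c$ with
\[a^2[K_y]+b^2[K_{y'}]+c^2[K_x]\le ac[B]+bc[B'].\]
By Lemma~\ref{le:count}, there are infinitely many orbits of radical
morphisms $P_y^a\oplus P_{y'}^b\to P_x^c$ modulo $J^2$. This is
impossible. The second claim is dual.

(2) Lemma~\ref{le:layer} implies that $K_z$ is $K_x$ or $K_y$. Suppose
$K_z=K_y$. Then $x,y,z$ are distinct, by (1). Also by (1),
\[A(x,z)=A(y,z)A(x,y)\qquad\text{and}\qquad\rad R_y=A(x,y)A(y,x).\]
Hence $A(y,z)(\rad R_y)A(x,y)\subseteq A(x,z)^+$. Put $e=e_x+e_y+e_z$. It
follows that the three local radicals, the bimodules $A(y,x)$, $A(z,x)$,
$A(z,y)$, and the bimodules $A(x,y)^+$, $A(y,z)^+$, $A(x,z)^+$ form an
ideal of $eAe$. The quotient is the tensor algebra of the species
$x\to y\to z$, which is of type $\widetilde G_2$. The same count, with
$y$ as the central vertex, shows that it is not discrete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:discrete}]
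Let $A$ be a counterexample of least length. Then $A$ is connected and
its proper factor algebras are representation-finite. If no arrow is
thick, $A$ is split, and Propositions~\ref{pr:finite}
and~\ref{pr:infinite} give a contradiction. So let $x\to y$ be thick, and
put $I=A(x,y)$.

Suppose first that $JI=0=IJ$. Then $I$ is an ideal, and $R_x,R_y$ are
fields by Lemma~\ref{le:thick}(1). Given a module $M$, choose a
complement $V$ in $e_xM$ to the kernel of the action of $I$, and a
complement to $IV$ in $e_yM$. By Lemma~\ref{le:thick}(1), this decomposes
$M$ as the direct sum of $V\oplus IV$ and an $A/I$-module. The first
summand is a representation of a species of type $G_2$, which is of
finite type \cite{DR}. So $A$ is representation-finite, a contradiction.

By duality we may now assume $JI\ne0$. By Lemma~\ref{le:thick}, there is
a unique arrow $y\to z$; it is thick and $K_z=K_x$. Let $K\subset L$ be
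the two fields. By Lemma~\ref{le:layer}, each $e_v(J^i/J^{i+1})e_u$ is
zero or a simple bimodule. So a non-zero product of two consecutive thick
arrows, taken modulo $J^3$, has one of two forms. If the outer field is
$L$, it is the multiplication $L\times L\to L$ up to a scalar, and has no
zero divisors. If the outer field is $K$, it is
$(b,a)\mapsto\varphi(ba)$ for a non-zero $K$-linear map
$\varphi\colon L\to K$. This pairing is non-degenerate but has zero
divisors.

Suppose a product of three consecutive arrows, two of them $x\to y\to z$,
is non-zero modulo $J^4$. By Lemma~\ref{le:thick}(2), the four fields
alternate between $K$ and $L$. Bracketing first the pair with outer field
$L$ shows that the triple product has no zero divisors. The other
bracketing shows that it has some. This contradiction gives
$J^3e_x=0=e_zJ^3$.

Thus $P_x$ has Loewy length three. Its socle is the simple module at $z$,
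because the pairing is non-degenerate. Both $P_x$ and $e_zA$ have length
$2[K_x]+[L]$ over $k$, so $P_x$ is injective. By the rejection lemma,
every other indecomposable module is annihilated by the socle of $P_x$,
which is a non-zero ideal. Again $A$ is representation-finite. This
contradiction completes the proof.
\end{proof}

\section{An open problem}

We have not proved Conjecture~\ref{co:BT} in full. The reduction in
\S\ref{se:discrete} shows that the following question is all that
remains.

\begin{question}
In the setting of \S\ref{se:discrete}, let $\kk$ be imperfect of
characteristic two. Suppose that $A$ is discrete and has an arrow whose
two fields form an extension of degree two. Is $A$ representation-finite?
\end{question}

Lemma~\ref{le:thick} has no analogue for such arrows, as the species of
types $B_n$, $C_n$ and $F_4$ show. Also, the structure constants of the
quadratic extension need not lie in $\kk$. So the lattices used in
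Lemma~\ref{le:family} are not available in general.

\end{document}
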